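# Exact critical exponents for planar percolation with heavy-tailed columnar disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bond percolation on $\mathbb Z^2$ in which the vertical edges on a random set of lines are open with probability $q$, and all other edges with probability $p<1/2$. The lines form a renewal process whose spacings have a tail of order $t^{-\phi}$, with $\phi>1$ and $\phi\ne2$. Put $\alpha=\min\{\phi,2\}$ and $\lambda=\alpha-\frac12-\sqrt{\alpha-\frac34}$. We prove that, for every $p$, at the critical value of $q$ the origin is connected to distance $n$ with averaged probability $(\log n)^{-\lambda+o(1)}$. We also identify the scaling limit of crossing heights. For $1<\phi<2$ the exponents vary continuously with $\phi$. For $\phi>2$ we obtain Fisher's value $\lambda=(3-\sqrt5)/2$. No assumption is made on the strength of the reinforcement. The main tool is a deterministic theorem: crossing probabilities of any vertically invariant planar model are governed by a one-dimensional potential.

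## 1 Introduction

### 1.1 Background and motivation

In Bernoulli bond percolation on $\mathbb Z^2$, each edge is open with probability $p$, and an infinite open cluster exists exactly when $p>1/2$. At $p=1/2$, the probability that the origin is connected to distance $n$ lies between two negative powers of $n$ [9]. It is natural to ask how much of this picture survives when the parameter varies randomly in space.

The effect is especially strong when the disorder is constant along columns, as in the Ising model of McCoy and Wu [17]. In Brochette percolation, the vertical edges on an i.i.d. set of lines are reinforced. Duminil-Copin, Hilário, Kozma and Sidoravicius [6] showed that any such reinforcement lowers the critical point. Castro, Sanchis and Silva [3] proved the same on slabs when the lines form a renewal process with a sufficiently large tail exponent. Hilário, Sá, Sanchis and Teixeira [10] established a phase transition on lattices stretched by heavy-tailed spacings; see also [2, 15]. These works decide whether percolation occurs in parts of the phase diagram. They do not describe the critical point of the disordered model.

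In physics, that description is due to Fisher [8], who treated the quantum version of the McCoy–Wu model by strong-disorder renormalization. He predicted that the logarithm of the vertical scale grows like the square root of the horizontal scale, and that averaged correlations involve the exponent $(3-\sqrt5)/2$. Juhász and Iglói [11] predicted the same for percolation with sufficiently strong columnar disorder. Broadly distributed disorder in spin chains was studied in [12]. Fisher's exponent is also a persistence exponent of Brownian motion [14], and in that form it was established by Cheliotis [4], who later studied one-sided stable potentials [5].

We determine the critical behaviour of the model of [3] in the plane, for every tail exponent $\phi\neq2$ and every subcritical bulk parameter $p$. For $\phi<2$ the exponents are explicit algebraic functions of $\phi$.

The renormalization heuristic rests on a merging rule. Two long-lived columns separated by a barrier behave as one. The logarithm of its lifetime is the sum of the two logarithmic lifetimes, minus the logarithmic cost of the barrier. There are two obstacles to using this rule. First, it is accurate only when these quantities are large and well separated, whereas for $p$ near $1/2$ there is no small parameter and no box-crossing estimate at intermediate scales. Second, percolation has no exactly additive quantity to which a limit theorem could be applied. We construct an approximately additive one, using only inequalities that hold in every environment. Heavy tails then supply the one lower bound on fluctuations that the argument needs.

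### 1.2 Model and main results

Let $\xi$ take values in $\{1,2,\dots\}$ and satisfy
$$\mathbb P(\xi>t)\sim c_0t^{-\phi}\qquad(t\to\infty),\tag{1}$$
with $c_0>0$ and $\phi>1$. Write $\bar\xi=\mathbb E\xi$. Let $\Lambda\subset\mathbb Z$ be the stationary renewal set with spacings distributed as $\xi$.

Given $\Lambda$, edges of $\mathbb Z^2$ are independent. A vertical edge in $\Lambda\times\mathbb Z$ is open with probability $q$, and any other edge with probability $p$. We denote this measure by $P^\Lambda_{p,q}$ and its average over $\Lambda$ by $\mathbb P_{p,q}$. Let $\mathcal C$ be the cluster of the origin $o$, let $B_n=[-n,n]^2$, and define
$$q_c(p)=\inf\{q:\mathbb P_{p,q}(o\leftrightarrow\infty)>0\},\qquad \alpha=\min\{\phi,2\},\qquad \lambda=\alpha-\tfrac12-\sqrt{\alpha-\tfrac34}.\tag{2}$$

**Theorem 1.** *Let $\phi>1$, $\phi\ne2$ and $0<p<1/2$. Then $p<q_c(p)<1$, and at $q=q_c(p)$,*
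$$\mathbb P_{p,q}(o\leftrightarrow\partial B_n)=(\log n)^{-\lambda+o(1)},\qquad \mathbb P_{p,q}(|\mathcal C|\ge n)=(\log n)^{-\lambda+o(1)},$$
$$\mathbb P_{p,q}\big(o\leftrightarrow\{-n,n\}\times\mathbb Z\big)=n^{-\lambda/\alpha+o(1)}.$$
*In particular, there is no infinite cluster at $q_c(p)$.*

Thus $\lambda$ increases from $0$ to $(3-\sqrt5)/2$ as $\phi$ goes from $1$ to $2$, and is constant for $\phi>2$. For example, $\lambda=1/4$ when $\phi=7/4$.

Given $\Lambda$, consider the strip between the lines $x=0$ and $x=n$. Let $T_n$ be the least height for which it is crossed vertically with probability at most $1/2$. Let $T_n^*$ be the least height for which it is crossed horizontally with probability at least $1/2$.

**Theorem 2.** *Under the assumptions of Theorem 1, at $q=q_c(p)$,*
$$n^{-1/\alpha}(\log T_n,\log T_n^*)\Longrightarrow\Big(\sup_{0\le x\le y\le1}(\mathcal X_y-\mathcal X_x),\ \sup_{0\le x\le y\le1}(\mathcal X_x-\mathcal X_y)\Big),$$
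*where $\mathcal X$ is a non-degenerate centred $\alpha$-stable Lévy process without positive jumps. For $\phi>2$ it is a Brownian motion.*

The critical point is located by the next result, which needs no renewal structure.

**Theorem 3.** *Let $\Lambda$ be any stationary ergodic random subset of $\mathbb Z$. There is a continuous function $\mu$ of $(p,q)\in(0,1)^2$ such that, almost surely,*
$$n^{-1}\log T_n\to\max(\mu,0),\qquad n^{-1}\log T_n^*\to\max(-\mu,0).$$
*For almost every $\Lambda$, percolation occurs if $\mu>0$ and does not occur if $\mu<0$. If $\Lambda$ has positive density, then for every $p$ we have $\mu(p,q)>0$ when $q$ is close enough to $1$.*

Theorems 1 and 2 leave open the boundary case $\phi=2$, light-tailed spacings, and slabs of positive thickness. We also do not determine the rate at which the percolation probability vanishes as $q\downarrow q_c$.

### 1.3 Notation

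**Strips.** Column $2x$ consists of the vertical edges on $\{x\}\times\mathbb Z$. Column $2x+1$ consists of the horizontal edges between the lines $x$ and $x+1$. A *strip* $I$ is a finite set of consecutive columns, $|I|$ is their number, and $II'$ is the union of two adjacent strips.

The *sides* of $I$ are the outermost vertical lines touched by its edges. Adjacent strips share a side, and an empty strip is a line without edges. We identify column $j$ with $[j/2,(j+1)/2)$, and a real interval with the strip of the columns it contains.

**Crossings.** Let $V_I(n)$ be the event that an open path of $I$ goes from height $0$ to height $n$. Let $H_I(n)$ be the event that an open path of $I$ joins its sides within the rows $0,\dots,n-1$. For a fixed environment with law $P$, put
$$T(I)=\min\{n\ge1:P(V_I(n))\le\tfrac12\},\qquad T^*(I)=\min\{n\ge1:P(H_I(n))\ge\tfrac12\},$$
$$R=\log T,\qquad F=\log T^*,\qquad M=\max(R,F).$$
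These functions increase with $I$. Theorems 2 and 3 refer to $T_n=T([0,n))$ and $T_n^*=T^*([0,n))$.

For a function $W$ and an interval $J=[a,b]$, write $W(J)=W(b)-W(a)$ and
$$\operatorname{rise}(J)=\sup_{K\subset J}W(K),\qquad \operatorname{fall}(J)=\sup_{K\subset J}(-W(K)),$$
where $K$ ranges over intervals.

**Asymptotics.** With $n$ the large parameter, an event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-k})$ for every $k$. We write $\zeta\prec u$ if, for every $\varepsilon>0$, we have $\zeta\le n^\varepsilon u$ w.o.p. When $\zeta$ depends on a strip, this is meant for all admissible strips simultaneously. The constants $c,C$ may change from line to line.

## 2 Proof overview and tools

We shall show that $R$ and $F$ are approximately the rise and fall of one function, the potential. This part of the argument applies to any *columnar measure*, that is, a product measure whose edge probabilities depend only on the column.

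Let $A\ge1$ be such that horizontal edges are open, and vertical edges closed, with probability at least $e^{-A}$. This class of measures is preserved by reflection and by planar duality. The complement of $V_I(n)$ is a dual horizontal crossing in $n$ rows, and the complement of $H_I(n)$ is a dual vertical crossing of height $n$. Hence duality exchanges $R$ and $F$.

Stacked boxes are independent, so $P(V_I(kn))\le P(V_I(n))^k$. Together with duality, this gives
$$\begin{aligned}P(V_I(n))&\le2^{-\lfloor n/T(I)\rfloor},&1-P(V_I(n))&\le2n/T(I),\\ 1-P(H_I(n))&\le2^{-\lfloor n/T^*(I)\rfloor},&P(H_I(n))&\le2n/T^*(I).\end{aligned}\tag{3}$$
For the second bound, use $k=\lfloor(T(I)-1)/n\rfloor$. Straight horizontal paths, primal and dual, show that
$$M(I)\le2A|I|.\tag{4}$$

The following lemma turns estimates on $R$ and $F$ into statements about clusters.

**Lemma 1.** (a) *Let $I_0\subset I_1\subset\cdots$ be a finite or infinite sequence of strips, and let $u_0\le u_1\le\cdots$. Suppose that $R(I_i)\ge u_i+g_i$ and $F(I_{i+1})\le u_i-g_i$, with $g_i\ge0$, whenever $I_{i+1}$ is defined. Then, with probability at least $1-C\sum_ie^{-g_i}$, a single cluster contains, for each such $i$, a path in $I_i$ from height $0$ to height $\lceil e^{u_i}\rceil$ and a path joining the sides of $I_{i+1}$.*

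(b) *Let $J=J_-J_+$, with $o$ on the common side. Suppose that $R(J)\le u-g$ and $F(J_\pm)\ge u+g$, with $g\ge0$. Then, with probability at least $1-Ce^{-g}$, the cluster $\mathcal C$ lies between the sides of $J$ and between the heights $\pm\lceil e^u\rceil$.*

*Proof.* (a) Put $N_i=\lceil e^{u_i}\rceil$. By (3), all the events $V_{I_i}(N_i)$ and $H_{I_{i+1}}(N_i)$ occur with the stated probability. The horizontal crossing of $I_{i+1}$ meets the vertical crossings of $I_i$ and $I_{i+1}$.

(b) A path leaving the box crosses its upper or lower half vertically, or crosses $J_-$ or $J_+$ horizontally. Apply (3). ∎

Our first proposition contains the percolation input. Parts (b) and (c) are the two halves of the merging rule.

**Proposition 1.** *There are absolute constants $C_0,C_1$ such that, for every columnar measure, the following hold.*

(a) *$F(II')\le F(I)+F(I')+C_0$.*

(b) *If $I,I'$ are disjoint substrips of $J$, then $F(I)+F(I')\le F(J)+R(J)+C_1\log(2A|J|)$.*

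*Both statements also hold with $R$ and $F$ exchanged.*

(c) *If $h=M(J)\ge2$, then $J$ contains a positive or a negative **brick** of height $h$. A strip $B$ is a positive brick if $R(B)\ge h-1$ and, for all strips $I,I'$ adjacent to $B$ on the left and on the right,*
$$(F(IBI')-h)_+\le(F(I)-h)_++(F(I')-h)_++C_1\log(2A|J|).\tag{5}$$
*Negative bricks are defined by exchanging $R$ and $F$.*

The potential is modelled on the decomposition of a function into its upward and downward truncated variations [16]. For $t>0$, let
$$U_t(J)=\max\sum_K(R(K)-t),\qquad U_t^*(J)=\max\sum_K(F(K)-t),\qquad S_t=U_t-U_t^*.$$
The maxima are over families, possibly empty, of disjoint substrips $K$ of $J$.

Note that $S_t(J)=0$ if $M(J)\le t$, and that $|S_t(J)|\le2A|J|$. By Proposition 1(a), cutting one member of a family in two costs at most $t+C_0$. Therefore
$$|S_t(JJ')-S_t(J)-S_t(J')|\le2t\qquad(t\ge C_0).\tag{6}$$
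Let $m_\Gamma(J)$ be the largest number of disjoint substrips of $J$ with $M\ge\Gamma/2$.

**Proposition 2.** *There is an absolute constant $C_2$ with the following property. Let $I$ be a strip, $\delta=C_2(A+\log|I|)$ and $\Gamma\ge16\delta$. Put $m=1+m_\Gamma(I)$ and $E=55m^3\sqrt{\delta\Gamma}$. Then, for all $J\subset I$ and $t\ge\Gamma$,*
$$\Big|R(J)-\max_{K\subset J}S_\Gamma(K)\Big|\le\Gamma+E,\qquad\Big|F(J)+\min_{K\subset J}S_\Gamma(K)\Big|\le\Gamma+E,$$
$$|S_\Gamma(J)-S_t(J)|\le t+E.$$

Theorem 3 follows from this proposition and the ergodic theorem. At the critical point the potential has no drift, and a multiscale argument identifies its fluctuations.

To state the outcome, let $W$ be continuous with $W(0)=0$. Put $W_+(x)=W(x)$ and $W_-(x)=-W(-x)$ for $x\ge0$. The *drawdown* of $W_\pm$ at $x$ is $\max_{[0,x]}W_\pm-W_\pm(x)$. Let $b_\pm(d)$ be the first point at which the drawdown equals $d$, and set
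$$Z_\pm(d)=\max_{[0,b_\pm(d)]}W_\pm,\qquad Z=Z_++Z_-,\qquad I(d)=[-b_-(d),b_+(d)].$$
Informally, the cluster of the origin lives for a time $e^{Z(d)}$ between two barriers of cost $e^d$. It escapes from them as long as $Z(d)>d$.

For $\vartheta\in(0,2)$, let $\lambda_\vartheta$ solve $\lambda_\vartheta+\sqrt{\lambda_\vartheta}=\vartheta$. The exponent in (2) is $\lambda=\lambda_{\alpha-1}$.

**Proposition 3.** *Under the assumptions of Theorem 1, let $q=q_c(p)$ and condition on $0\in\Lambda$. There is $c_1\in(0,1)$ such that, for each $\varepsilon\in(0,1/10)$ and each large $D$, one can couple $\Lambda$ with a continuous function $W$ having the following properties. Parts* (i) *and* (ii) *hold w.o.p. in $D$, for all $d\in[D^\varepsilon,D]$.*

(i) *For every $J\subset I(d)$, we have $|R(J)-\operatorname{rise}(J)|\le d^{1-c_1}$ and $|F(J)-\operatorname{fall}(J)|\le d^{1-c_1}$.*

(ii) *The length of $I(d)$ is at most $d^{\alpha+\varepsilon}$, and is at least $d^{\alpha-\varepsilon}$ if $Z(d)\ge d$. Moreover, $I(d)$ contains at most $d^{c_1/4}$ disjoint intervals with rise at least $\varepsilon d/4$.*

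(iii) *For each $\theta\in[1/2,3/2]$,*
$$\mathbb P\big(Z(d)\ge\theta d\text{ for all }d\in[D^\varepsilon,D]\big)=D^{-(1-\varepsilon)\lambda_{\theta(\alpha-1)}+o(1)}.$$

Section 3 proves Proposition 1. Section 4 proves Proposition 2 and Theorem 3. Section 5 contains the multiscale argument, and the proofs of Proposition 3 and Theorems 1 and 2.

## 3 Proof of Proposition 1

By duality it suffices to prove (a) and (b) as displayed. We begin with a gluing estimate.

**Lemma 2.** *Let $I,B,I'$ be consecutive strips and $N\ge1$ an integer. Suppose that any $z$ on the left side of $B$ and any $z'$ on its right side, with heights differing by less than $N$, are joined with probability at least $\pi$ by an open path of $B$ within vertical distance $10N$ of $z$. Then*
$$T^*(IBI')\le\frac{Cnn'}{\pi N},\qquad n=\max(N,T^*(I)),\quad n'=\max(N,T^*(I')).$$

*Proof.* By reflection, assume $n\ge n'$. With probability at least $1/2$, the event $H_I(n)$ occurs. Select a crossing by a fixed rule and call its right endpoint $z$.

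The event $H_{I'}(n')$ has probability at least $1/2$, and its rows are covered by at most $2n'/N$ windows of $N$ rows. By vertical translation invariance, for any given window there is, with probability at least $N/(4n')$, a crossing of $I'$ that starts in the window and stays within vertical distance $n'$ of it. Use the window that begins at the height of $z$, and call the starting point $z'$.

The three strips have disjoint edge sets. Hence $IBI'$ is crossed within $Cn$ fixed rows with probability at least $\pi N/(8n')$. The last bound in (3) finishes the proof. ∎

*Proof of (a).* Apply Lemma 2 with $B$ empty and $N=\pi=1$.

*Proof of (b).* Let $n=T^*(J)$ and $s=T(J)\lceil\log_2(4n)\rceil$. By (4), $s\le CA|J|\,T(J)$. If $s>n$, then $T^*(I)T^*(I')\le n^2\le ns$, which suffices. So assume $s\le n$.

By (3), the probability that some open path of $J$ in the rows $0,\dots,n-1$ has vertical extent at least $s$ is at most $nP(V_J(s))\le1/4$. So, with probability at least $1/4$, the strip $J$ is crossed within one of $\lceil n/s\rceil$ windows of $2s$ rows. Both $I$ and $I'$ are then crossed in that window. Independence and (3) give
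$$\frac14\le\frac{2n}s\cdot\frac{4s}{T^*(I)}\cdot\frac{4s}{T^*(I')}.$$
Thus $T^*(I)T^*(I')\le128\,ns$, which proves (b).

*Proof of (c).* Let $N=e^h$, an integer at least $8$, and let $n=N-1$. For $K\subset J$, let $\Phi(K)$ be the larger of the probabilities of $V_K(n)$ and of its dual analogue. Then $\Phi(J)>1/2$. Choose $B\subset J$ maximizing
$$\Phi(B)-\frac{|B|}{4|J|}.$$
By duality we may assume $\Phi(B)=P(V_B(n))$, and we show that $B$ is a positive brick. Since $P(V_B(n))>1/4$, (3) gives $T(B)\ge N/2$. Hence $R(B)\ge h-1$.

**Step 1: long arms from the sides.** Let $B^-$ be $B$ without its last column, and let $\mathcal D=V_B(n)\setminus V_{B^-}(n)$. Maximality gives $P(\mathcal D)\ge1/(4|J|)$. In particular the last column consists of vertical edges, which lie on the right side of $B$.

We use a variant of the classical lowest-crossing argument, working between heights $0$ and $n$. Let $\mathcal K$ be the set of vertices joined to the bottom row in $B^-$, and let $z$ be its highest point on the right side. On $\mathcal D$, a vertical crossing of $B$ leaves $\mathcal K$ for the last time through an edge of the last column. The rest of the crossing avoids $\mathcal K$, so by planarity it cannot start below $z$. Therefore $z+(0,1)$ is joined to the top row outside $\mathcal K$.

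Define $z'$ symmetrically, as the lowest point on the right side joined to the top row in $B^-$. On $\mathcal D$ it lies above $z$. Hence either $z$ is below height $n/2$ or $z'$ is above it, and the two cases are exchanged by reflection.

Conditionally on $\mathcal K$, the point $z$ is fixed, and the edges that do not touch $\mathcal K$ keep their law. Put $s=\lfloor n/2\rfloor$. It follows that any given vertex $v$ of the right side is joined in $B$ to the row $s$ units above it, within vertical distance $n$, with probability at least $1/(8|J|)$.

Some fixed vertex of that row is therefore reached with probability at least $c|J|^{-2}$. Reflect in that row and use the FKG inequality: $v$ is joined to $v+(0,2s)$ with probability at least $c|J|^{-4}$. Now use six translates of this event, and note that $6s\ge2N$. With probability at least $c|J|^{-24}$, the vertex $v$ is joined to the rows $2N$ above and $2N$ below it, within vertical distance $4N$. The same holds on the left side.

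**Step 2: joining the sides.** Take one vertex on each side, with heights differing by less than $N$. Their arms both cross some common window of $N$ rows. Since $T^*(B)\le N$, this window is crossed horizontally with probability at least $1/2$, and such a crossing meets both arms. By the FKG inequality, Lemma 2 applies with $\pi=c|J|^{-48}$. Taking logarithms gives (5). ∎

## 4 The potential

### 4.1 Proof of Proposition 2

Choose $C_2$ so that $\delta$ exceeds $2A$ and the error terms of Proposition 1 inside $I$. Put $s=\sqrt{\delta\Gamma}$, so that $\delta\le s\le\Gamma/4$.

Adding a column to a strip increases $M$ by at most $2\delta$. Hence $I$ splits into at most $m$ strips with $M\le\Gamma/2+2\delta$, and $M(I)\le m\Gamma$. For $t\ge\Gamma/2$, the maxima defining $U_t$ and $U_t^*$ are attained by families with at most $m$ members. So both are non-increasing and $m$-Lipschitz in $t$.

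**Step 1: decomposition at one level.** Fix $J\subset I$ and $t\ge\Gamma$. Choose in $J$ a maximal family of disjoint bricks with heights in $[t,t+2\delta]$, and fix a sign for each. There are at most $m$ of them. Each component of the rest of $J$ has $M<t$. Otherwise it would contain a strip with $M\in[t,t+2\delta]$, and hence another brick.

For a negative brick $B$ of the family, (5) gives
$$(R(KBK')-t)_+\le(R(K)-t)_++(R(K')-t)_++3\delta.\tag{7}$$
Thus, for any strip $K\subset J$, we can bound $(R(K)-t)_+$ by deleting the negative bricks and summing over the remaining components, at a cost $3\delta$ for each brick that meets $K$. If a brick sticks out of $K$, first enlarge $K$ to contain it. The same holds for $F$ and positive bricks.

Delete the negative bricks from $J$. Call a remaining component a *positive stretch* if it contains a positive brick. Cutting at positive bricks shows that every positive stretch $Q$ satisfies
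$$F(Q)\le t+3m\delta.\tag{8}$$
Let $r_t^+$ be the number of positive stretches, and define $r_t^-$ symmetrically. These count the maximal runs of bricks of each sign, so $e_t=r_t^+-r_t^-$ lies in $\{-1,0,1\}$.

**Step 2: the stretches are almost optimal.** Take an optimal family for $U_t(J)$, with at most $m$ members, and cut it at the negative bricks. At most $2m$ pairs (member, brick) intersect, so the cost is at most $6m\delta$. Discard the pieces with $R\le t$. At most $m$ pieces remain, and each lies in a positive stretch.

Replace two consecutive pieces in the same stretch by the smallest strip containing both. By (8) and the dual form of Proposition 1(b), this costs at most $(3m+1)\delta$. When each stretch has at most one piece, replace that piece by the whole stretch. A stretch with no piece can be added at a cost $\delta$. Altogether,
$$U_t(J)\le\sum_Q(R(Q)-t)+11m^2\delta,$$
where $Q$ ranges over the positive stretches. They form an admissible family at every level $t'$. Therefore
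$$U_{t'}(J)\ge U_t(J)-r_t^+(t'-t)-11m^2\delta,\tag{9}$$
and likewise for $U^*$ with $r_t^-$.

**Step 3: summation over levels.** Apply (9) to $U$ with $t'=t+s$, and to $U^*$ with $t'=t-s$:
$$(U_t-U_{t+s})-(U^*_{t-s}-U^*_t)\le se_t+22m^2\delta.$$
Sum this over $t_j=\Gamma+js$ with $0\le j<k$, where $k\le k_0=\lceil m\Gamma/s\rceil$. Shifting the levels of $U^*$ by $s$ costs at most $ms$. Then exchange $U$ and $U^*$. Since $22m^2\delta k_0\le44m^3s$, we obtain
$$\Big|S_\Gamma(J)-S_{t_k}(J)-s\sum_{j<k}e_{t_j}\Big|\le45m^3s.\tag{10}$$
As $S_t(J)=0$ for $t\ge t_{k_0}$, the Lipschitz bound and (10) give the last assertion of the proposition.

There are no positive bricks when $t>R(J)+\delta$, so $e_t\le0$ at those levels. Taking $k=k_0$ in (10) yields $S_\Gamma(J)\le R(J)+E$. This applies to every substrip of $J$ as well.

**Step 4: the reverse bound.** Choose $J'\subset J$ maximizing $R(J')-4\delta m_\Gamma(J')$, and put $t^*=R(J')-4\delta$. Then $t^*\ge R(J)-4m\delta$. If $t^*<\Gamma$, the empty strip gives $\max_KS_\Gamma(K)\ge R(J)-\Gamma-E$. So assume $t^*\ge\Gamma$.

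Decompose $J'$ at a level $t\in[\Gamma,t^*]$; there is at least one brick. Suppose $J'=KBK'$ with $B$ a negative brick. Then $m_\Gamma(K)$ and $m_\Gamma(K')$ are smaller than $m_\Gamma(J')$, so maximality gives $R(K),R(K')\le t^*$.

If $B$ were the first or the last brick, one of $R(K),R(K')$ would be below $t$. Then (7) would read $t^*+4\delta-t\le t^*-t+3\delta$, which is false. So the first and last bricks are positive, and $e_t=1$.

At $t=t^*$ the same computation excludes every negative brick. By (8), $M(J')\le t^*+4m\delta$, and so $e_t=0$ for $t>t^*+5m\delta$. Now (10) gives
$$S_\Gamma(J')\ge t^*-\Gamma-5m\delta-s-45m^3s\ge R(J)-\Gamma-E.$$
This proves the assertion for $R$. The one for $F$ follows by duality. ∎

### 4.2 Proof of Theorem 3

In this subsection, $C$ is an absolute constant unless stated otherwise.

**The limits.** Let $\Gamma=Au$, with $u$ larger than an absolute constant. If $|I|\le u^{10/9}$, then (4) gives $m\le5u^{1/9}$. So Proposition 2 applies with $E\le\Gamma$, and $|S_\Gamma(I)-S_{2\Gamma}(I)|\le3\Gamma$. Cutting an arbitrary strip into such pieces and using (6), we get
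$$|S_{Au}(J)-S_{2Au}(J)|\le CA(u+|J|u^{-1/9}).$$
Sum this over $u,2u,4u,\dots$ up to a level $u'\in[L^{9/10},2L^{9/10}]$. At the level $Au'$, Proposition 2 applies to strips of $L$ columns. For large $L$ and $|J|\le L$, this gives
$$\Big|R(J)-\max_{K\subset J}S_{Au}(K)\Big|+\Big|F(J)+\min_{K\subset J}S_{Au}(K)\Big|\le CA(Lu^{-1/9}+L^{9/10}).\tag{11}$$

By (6) and Kingman's theorem, $S_\Gamma([0,n))/n$ converges almost surely to a constant $\nu_\Gamma$, and
$$|\mathbb ES_\Gamma([0,n))-n\nu_\Gamma|\le2\Gamma.\tag{12}$$
For $J=[0,n)$, the maximum and minimum in (11), divided by $n$, converge to $\max(\nu_{Au},0)$ and $\min(\nu_{Au},0)$. Letting $u\to\infty$ gives the limits in the theorem, for a constant $\mu$ satisfying
$$|\nu_{Au}-\mu|\le CAu^{-1/9}.\tag{13}$$

**Continuity.** Fix $n$. If $(p',q')$ is close enough to $(p,q)$, then by (3) the values of $R$ and $F$ on substrips of $[0,n)$ change by at most $\log2$, in each of the finitely many environments. Hence $S_\Gamma([0,n))$ changes by at most $CAn/\Gamma$. By (12) and (13), $\mu$ changes by at most $C(Au/n+1/u+Au^{-1/9})$. Choosing first $u$ and then $n$ proves continuity.

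**The two phases.** If $\mu>0$, apply Lemma 1(a) with $I_i=[0,2^i)$, $u_i=\mu2^{i-1}$ and $g_i=\mu2^{i-2}$, starting from a large $i$. This produces an infinite cluster with positive probability, and by the FKG inequality $P^\Lambda_{p,q}(o\leftrightarrow\infty)>0$.

If $\mu<0$, apply Lemma 1(b) to $J_-=[-n,0)$ and $J_+=[0,n)$. Here $F(J_\pm)\sim|\mu|n$ and $R(J_-J_+)=o(n)$, so $\mathcal C$ is almost surely finite.

**Large $q$.** Let $\Lambda$ have density $\rho>0$. Fix $p$, and take $A=-\log(1-q)\to\infty$. Each reinforced column has $R\ge A-1$, while $F([0,n))\le C(p)n$ for all $q$. For fixed $n$, iterating the dual form of Proposition 1(b) gives $\mathbb ER([0,n))\ge\rho nA-o(A)$. Also $U^*_{Au}([0,n))=0$ for large $A$. By (12) and (13),
$$\mu\ge A\big(\rho-3u/n-Cu^{-1/9}-o(1)\big).$$
This is positive if we choose $u$, then $n$, then $q$ large enough. ∎

## 5 Multiscale scheme

From now on we assume (1) and $p<1/2$, and constants may depend on $p$ and on the law of $\xi$.

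Consider first a strip of $2g$ columns in which all edges have parameter $p$, and let $F_g$ be its value of $F$. Exponential decay in subcritical percolation [9] and (3) give $R\le C\log(2g)$ and $F_g\ge cg-C$. By Proposition 1(a), the limit $2\kappa=\lim F_g/g>0$ exists and $F_g\ge2\kappa g-C_0$. By Proposition 1(b), $2F_g\le F_{2g}+C\log(2g)$, and iterating gives $F_g\le2\kappa g+C\log(2g)$.

In particular $\mu(p,p)<0$. Theorem 3 and monotonicity in $q$ now show that
$$p<q_c(p)<1\qquad\text{and}\qquad\mu(p,q_c(p))=0.$$
We fix $q=q_c(p)$ and, until Section 5.4, condition on $0\in\Lambda$.

A *cell* is a strip $[x,x')$ between consecutive points of $\Lambda$. Cells are i.i.d., and an *$n$-block* is a strip made of $n$ consecutive cells. The estimates above show that every non-empty strip $K$ inside a cell satisfies
$$R(K)+\big|F(K)-\kappa|K|\big|\le C\log(2|K|),\qquad\big|S_t(K)+\kappa|K|\big|\le2t\ \text{ if }t\ge C\log(2|K|).\tag{14}$$
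Let $g(J)$ be the largest number of columns that $J$ shares with one cell. Let $L_t(J)$ be the number of columns of $J$ that belong to cells with more than $t$ columns.

We have $|S_t(J)|\le C|J|$, and $\xi$ has moments of all orders below $\phi$. By Hölder's inequality, the exceptional events in w.o.p. statements therefore contribute negligibly to first moments of $S_t$. When $\phi>2$ the same is true of second moments.

### 5.1 Fluctuations at the critical point

Let $h(n)$ be the smallest median of $M$ on an $n$-block, and put
$$\chi=\limsup_{n\to\infty}\frac{\log h(n)}{\log n}.$$
By (4), $\chi\le1$. By (1) and (14), the longest cell forces $\chi\ge1/\phi$. We shall prove that $\chi=1/\alpha$.

**Lemma 3.** *Let $\varepsilon>0$, $n^{1/2}\le\ell\le n$ and $\Gamma\ge\ell^{\chi+\varepsilon}$. For strips $J$ in an $n$-block,*
$$m_\Gamma(J)\prec\frac n\ell\Big(1+\frac{g(J)}\Gamma\Big),\qquad R(J)\prec\frac n\ell\,\Gamma,\qquad|S_\Gamma(J)+\kappa L_\Gamma(J)|\prec\frac n\ell\,\Gamma.$$

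*Proof.* Starting from the left, add cells until $M\ge\Gamma/2$. Set the last cell apart and start again. The rounds are i.i.d., and each uses more than $\ell$ cells with probability at least $1/2$, because $h(\ell)<\Gamma/2$. So the block is partitioned into $\prec n/\ell$ pieces, each of which is a single cell or has $M<\Gamma/2$.

A strip with $M\ge\Gamma/2$ either straddles a partition point or occupies at least $c\Gamma$ columns of a cell that was set apart. This proves the first bound. The second follows from Proposition 1(a) and (14).

For the third, use (6) and (14), together with $S_\Gamma=0$ on the pieces with $M<\Gamma/2$. The cells inside those pieces have at most $C\Gamma$ columns. Since $\Gamma\ge\ell^{1/\phi}$, only $\prec n/\ell$ cells have more than $\Gamma$ columns, so their contribution to $L_\Gamma$ is $\prec\Gamma n/\ell$. ∎

Set $\gamma=\chi^2/80$ and $\Gamma_n=n^{\chi-\gamma}$. The next lemma shows that the errors in the potential are smaller, by a power of $n$, than its fluctuations.

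**Lemma 4.** *Let $n^{\chi-2\gamma}\le\Gamma\le t$. For strips $J$ in an $n$-block:*

(a) *$|S_\Gamma(J)-S_t(J)|\prec t$.*

(b) *If $g(J)\le n^\chi$, then $|R(J)-\max_{K\subset J}S_\Gamma(K)|+|F(J)+\min_{K\subset J}S_\Gamma(K)|\prec\Gamma$.*

(c) *$|S_{\Gamma_n}(J)+\kappa L_{n^\chi}(J)|\prec n^\chi$.*

(d) *For large $n$, every block $Q$ with a fixed number of cells, at most $n$, satisfies $|\mathbb ES_{\Gamma_n}(Q)|\le3\Gamma_n$.*

*Proof.* Suppose $g(J)\le n^\chi$, and use Lemma 3 with $\ell=\lfloor n^{1-3\gamma/\chi}\rfloor$. It gives $m_\Gamma(J)\prec n^{5\gamma/\chi}=n^{\chi/16}$. Proposition 2 applies to $J$ with $\delta\le C\log n$, and
$$E\prec n^{3\chi/16}\,\Gamma^{1/2}\le n^{-c}\,\Gamma.$$
This proves (b), and (a) for such $J$. A general $J$ meets $\prec1$ cells with more than $n^\chi$ columns. Cutting these out and using (6) and (14) gives (a).

For (c), use (a) with $t=n^{\chi+\varepsilon}$, then Lemma 3 with $\ell=n$, and let $\varepsilon$ be arbitrarily small.

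For (d), the analogue of (12) for blocks states that a block $Q$ of $k$ cells satisfies $|\mathbb ES_\Gamma(Q)-k\bar\xi\nu_\Gamma|\le2\Gamma$. Take expectations in (a) with $t=2\Gamma$ and $n=\lfloor\Gamma^{1/(\chi-2\gamma)}\rfloor$:
$$|\nu_\Gamma-\nu_{2\Gamma}|\le\Gamma^{1-1/(\chi-2\gamma)+o(1)}.$$
The exponent is negative, and $\nu_\Gamma\to\mu=0$ as $\Gamma\to\infty$. Summing over dyadic levels gives the same bound for $|\nu_\Gamma|$. Hence $n|\nu_{\Gamma_n}|=o(\Gamma_n)$. ∎

Let $X$ be the continuous function with $X(0)=0$ that is linear on each cell, with increment $2\kappa(\bar\xi-\xi)$ on a cell of spacing $\xi$. It is the interpolation of a centred random walk.

**Lemma 5.** *If $\chi>1/2$, then for strips $J$ in an $n$-block,*
$$|S_{\Gamma_n}(J)-X(J)|\prec n^{\chi-\gamma+\gamma/(2\chi)}.\tag{15}$$
*Consequently $\chi\le1/\alpha$, and $\chi=1/\phi$ if $\phi<2$.*

*Proof.* Put $\Gamma=\Gamma_n$ and divide the block into $\ell$-blocks, where $\ell=\lfloor n^{1-\gamma/\chi-\varepsilon}\rfloor$. Since $\chi\ge1/\alpha$, we have $\ell\le\Gamma^{\alpha}$.

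Inside an $\ell$-block, $X(J)+\kappa L_\Gamma(J)$ is, up to $O(\Gamma)$, a sum of i.i.d. variables bounded by $C\Gamma$. Their mean is $O(\Gamma^{1-\phi})$ and their variance is $O(\Gamma^{2-\alpha}\log\Gamma)$. Bernstein's inequality gives $|X(J)+\kappa L_\Gamma(J)|\prec\Gamma$. By Lemma 3, $|S_\Gamma(J)-X(J)|\prec\Gamma$ inside each $\ell$-block.

Condition every $\ell$-block on this difference being at most $n^\varepsilon\Gamma$ for all its substrips. The blocks remain independent. By (6), changing one of them changes the value of $S_\Gamma-X$ on a union of consecutive blocks by at most $Cn^\varepsilon\Gamma$. The mean of that value is $O(\Gamma)$ by Lemma 4(d). McDiarmid's inequality bounds the value by $\prec n^\varepsilon\Gamma\sqrt{n/\ell}$. Adding the two incomplete blocks, and letting $\varepsilon$ be arbitrarily small, proves (15).

The exponent in (15) is smaller than $\chi$. Suppose $\chi>1/\alpha$. With probability tending to one, all cells of an $n$-block have at most $n^\chi$ columns and $\max_J|X(J)|\le n^{\chi-c}$. By (15) and Lemma 4(b), $h(n)\le n^{\chi-c'}$ for large $n$, with $c'>0$. This contradicts the definition of $\chi$. ∎

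When $\phi>2$ the potential is no longer close to $X$. We must then exclude the possibility that its Gaussian fluctuations cancel. Let $Y_n$ be the value of $S_{\Gamma_n}$ on an $n$-block, and let $s_n$ be its standard deviation.

**Lemma 6.** *If $\phi>2$, then $\chi=1/2$, and $s_n/\sqrt n\to\sigma>0$ along powers of two.*

*Proof.* By (6) and Lemma 4(a), $Y_{2n}$ differs from the sum of the variables $Y_n$ of its two halves by at most $n^\varepsilon\Gamma_n$ in $L^2$. So $|s_{2n}-\sqrt2s_n|\le n^\varepsilon\Gamma_n$. Since $\chi-\gamma<1/2$, there is $\sigma\ge0$ with
$$|s_n-\sigma\sqrt n|\le Cn^\varepsilon\Gamma_n.$$

Suppose $\sigma=0$. With Lemma 4(d), this gives $\|Y_n\|_2\le Cn^{\chi-\gamma+\varepsilon}$. Split an $n$-block into $k\asymp n^{\gamma/4}$ blocks of $\ell$ cells, with $k$ a power of two. By Markov's inequality, with probability tending to one, the sum of $|Y_\ell|$ over these blocks is at most $n^{\chi-\gamma/2}$.

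Apply Lemma 4(c) to each whole $\ell$-block. It shows that $L_{\ell^\chi}\le n^{\chi-c}$ on each of them, so every cell has at most $n^{\chi-c}$ columns. Applied again, it gives $|S_{\Gamma_\ell}(J)|\le Cn^{\chi-c}$ for every $J$ inside an $\ell$-block.

By (6) and Lemma 4(a), $|S_{\Gamma_n}(J)|\le n^{\chi-c'}$ for every $J$ in the $n$-block. Lemma 4(b) then bounds $h(n)$ by a power of $n$ smaller than $\chi$. As $h$ is increasing, this contradicts the definition of $\chi$. Hence $\sigma>0$.

Finally, (1) and $\chi\phi\ge1$ give $\|L_{n^\chi}\|_2\le Cn^\chi$ on an $n$-block. By Lemma 4(c), $s_n\le n^{\chi+\varepsilon}$ for every $\varepsilon>0$ and large $n$. So $\chi\ge1/2$. ∎

### 5.2 A persistence exponent

Let $Z^\circ_\pm$ and $Z^\circ$ be the functions $Z_\pm$ and $Z$ when $W_+$ and $W_-$ are independent standard Brownian motions. For $\vartheta=1$, the next lemma is the computation of Fisher [8] and of [14], made rigorous in [4]. We need other barriers, since the barrier $\vartheta=\phi-1$ produces the exponent for $\phi<2$.

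**Lemma 7.** *For $\vartheta\in(0,2)$, as $K\to\infty$,*
$$\mathbb P\big(Z^\circ(d)\ge\vartheta d\text{ for all }d\in[1,K]\big)=K^{-\lambda_\vartheta+o(1)}.$$

*Proof.* The depths of the excursions of Brownian motion below its maximum, indexed by that maximum, form a Poisson process of intensity $dz\,dh/h^2$. The variable $Z_\pm^\circ(d)$ is the index of the first excursion of depth at least $d$. It is exponential with mean $d$. As a function of $d$, it jumps at rate $1/d$ by independent exponential amounts of mean $d$.

Thus, in the time $\log d$, the process $w_d=Z^\circ(d)/d$ is Markov and stationary, with Gamma$(2)$ marginals and generator
$$\mathcal Lf(w)=-wf'(w)+2\int_0^\infty\big(f(w+y)-f(w)\big)e^{-y}\,dy.$$
Let $a=\lambda_\vartheta\in(0,1)$ and $G(w)=w^a-aw^{a-1}$. Put
$$f_\vartheta(w)=G(w)-G'(w)=w^{a-2}\big((w-a)^2-a\big).$$
Then $\int_0^\infty f_\vartheta(w+y)e^{-y}dy=G(w)$, and so
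$$\mathcal Lf_\vartheta=-wf_\vartheta'+2G'=-af_\vartheta.$$
The function $f_\vartheta$ vanishes at $a+\sqrt a=\vartheta$. For $w>\vartheta$ it satisfies $0<f_\vartheta(w)\le w^a$.

Let $\mathcal A_\vartheta$ be the event in the lemma. The process $w$ moves downwards continuously, so optional stopping gives
$$\mathbb E[f_\vartheta(w_K);\mathcal A_\vartheta]=c(\vartheta)K^{-a},\qquad c(\vartheta)>0.$$
As $w_K$ has all moments bounded, Hölder's inequality gives the lower bound.

For the upper bound, let $\vartheta'<\vartheta$. Then $\mathcal A_\vartheta\subset\mathcal A_{\vartheta'}$, and $f_{\vartheta'}$ is bounded away from zero on $[\vartheta,\infty)$. Hence $\mathbb P(\mathcal A_\vartheta)\le CK^{-\lambda_{\vartheta'}}$. Let $\vartheta'\uparrow\vartheta$. ∎

### 5.3 Proof of Proposition 3

Let $Q_n$ be the $2n$-block centred at the origin. We construct $W$ so that (iii) holds, together with the following two properties. The constant $c_2\in(0,\gamma]$ does not depend on $\varepsilon$.

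(A) For $D^\varepsilon\le n\le D^3$ and $J\subset Q_n$, we have $|W(J)-S_{\Gamma_{2n}}(J)|\prec n^{1/\alpha-c_2}$.

(B) For every $\eta>0$, w.o.p., $I(d)\subset Q_n$ with $n=\lceil d^{\alpha+\eta}\rceil$, for all $d\in[D^\varepsilon,D]$.

**The case $\phi<2$.** Take $W=X$. Property (A) is (15). Property (B) holds because, w.o.p., each half of $Q_n$ contains a cell on which $X$ falls by more than $d$.

To prove (iii), cut the walk $W_+$ at its strict ascending ladder epochs. This gives i.i.d. pairs $(\mathsf h_i,\Delta_i)$, where $\mathsf h_i\in(0,2\kappa\bar\xi]$ is the $i$-th ladder height and $\Delta_i$ is the depth of the preceding excursion. Put $\bar{\mathsf h}=\mathbb E\mathsf h_1$ and $\pi(d)=\mathbb P(\Delta_1\ge d)$. Then
$$Z_+(d)=\sum_{i<\tau(d)}\mathsf h_i,\qquad\tau(d)=\min\{i:\Delta_i\ge d\}.$$
By the law of large numbers, $\pi(d)Z_+(d)/\bar{\mathsf h}$ converges in law to a standard exponential variable.

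On the other hand, the rescaled walk converges to a $\phi$-stable process without positive jumps. For such a process, the maximum before the first drawdown of size $d$ is exponential with rate $\mathsf W'(d)/\mathsf W(d)=(\phi-1)/d$, where $\mathsf W(x)\propto x^{\phi-1}$ is the scale function ([1, Chapter VII], [13, Chapter 8]). Comparing the two limits gives
$$\pi(d)\sim(\phi-1)\bar{\mathsf h}/d.$$

Let $\Delta_i^\circ$ be the largest depth of a Brownian excursion with index in $[i-1,i)$, so that $\mathbb P(\Delta_i^\circ\ge u)=1-e^{-1/u}$. Define $u(d)$ by $1-e^{-1/u(d)}=\pi(d)$, and couple $\Delta_i$ with $\Delta_i^\circ$ by quantiles. Then
$$|\tau(d)-Z_+^\circ(u(d))|\le1,\qquad u(d)\sim\frac d{(\phi-1)\bar{\mathsf h}}.$$
By Hoeffding's inequality, w.o.p., $|\sum_{i\le k}\mathsf h_i-k\bar{\mathsf h}|\le k^{2/3}+D^{\varepsilon/2}$ for all $k$. Do the same independently for $W_-$. Uniformly in $d\ge D^\varepsilon$, we get
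$$\frac{Z(d)}d=\frac{1+o(1)}{\phi-1}\cdot\frac{Z^\circ(u(d))}{u(d)}+o(1).$$
So the event in (iii) lies, w.o.p., between two events of Lemma 7 with barriers arbitrarily close to $\theta(\phi-1)$, after Brownian scaling. This proves (iii).

**The case $\phi>2$.** We describe the right half-line; the left is treated in the same way, independently. Fix a large constant $k$, depending only on $\phi$. Divide the half-line into consecutive blocks $\mathsf B_j$, indexed by $j\ge\lceil D^{\varepsilon/(2k+2)}\rceil$. The block $\mathsf B_j$ has $\ell_j$ cells, where $\ell_j$ is the largest power of two not exceeding $j^k$.

Let the increment of $W$ over an initial segment $J$ of $\mathsf B_j$ be $S_{\Gamma_{\ell_j}}(J)$, and interpolate linearly across columns. For $n\ge D^\varepsilon$, the first $n$ cells meet $O(n^{1/(k+1)})$ blocks. So (6) and Lemma 4(a) give (A) if $k$ is large.

Put $t_j=\ell_j^{1/2+1/(10k)}$. Call $\mathsf B_j$ *good* if $|S_{\Gamma_{\ell_j}}(J)|\le t_j$ for all $J\subset\mathsf B_j$. By Lemma 4(c), a block is bad with probability at most $C\ell_j^{1-\phi/2}\le Cj^{-2}$. By the same lemma, even in bad blocks the upper bound $S_{\Gamma_{\ell_j}}(J)\le t_j$ holds w.o.p.

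Sample the environment as follows. Take independent blocks $\mathsf B_j'$ conditioned to be good. Independently, with the appropriate probability, replace each one by a block conditioned to be bad. With probability tending to one no block is replaced, and the number of replacements is always $\prec1$.

Let $Y_j'$ be the increment of $W$ over $\mathsf B_j'$. By Lemma 4(d) and the Cauchy–Schwarz inequality, $|\mathbb EY_j'|\le C\ell_j^{1/2-c}$, with $c$ independent of $k$. On an $\ell$-block we have $\mathbb EL_{\sqrt\ell}^2=o(\ell)$, since $\phi>2$. So Lemmas 4(c) and 6 give $\operatorname{Var}Y_j'\sim\sigma^2\ell_j$.

Use Skorokhod's embedding [7] to realize the partial sums of $Y_j'-\mathbb EY_j'$ in a standard Brownian motion $\beta$. During the $j$-th step, $\beta$ moves by at most $2t_j$. The durations of the steps are independent, with means $\operatorname{Var}Y_j'$ and exponential tails at scale $t_j^2$. Hence, w.o.p., the first $n\ge D^\varepsilon$ cells take a time $(1+o(1))\sigma^2n$.

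Let $\tau$ map each block linearly onto its time interval. For large $k$ there is $c>0$ such that, w.o.p., for all $x\le y$ in the first $n$ cells and all $D^\varepsilon\le n\le D^3$,
$$W_+(y)-W_+(x)\le\beta(\tau(y))-\beta(\tau(x))+n^{1/2-c}.\tag{16}$$
The error accounts for the means, for two incomplete blocks, and for the replaced blocks, each of which adds at most $2t_j$. If no block is replaced, the reverse inequality holds as well, with error $-n^{1/2-c}$.

Brownian motion has a drawdown of size $2d$ before time $d^{2+\eta/2}$ w.o.p., so (16) gives (B). It also gives, w.o.p. and uniformly in $d\in[D^\varepsilon,D]$,
$$Z(d)\le Z^\circ(d+o(d))+o(d).$$
If no block is replaced, then also $Z(d)\ge Z^\circ(d-o(d))-o(d)$. That event is independent of the Brownian motions, so Lemma 7 proves (iii).

**Parts (i) and (ii).** Put $c_1=c_2/2$. Take $\eta>0$ small, and let $n=\lceil d^{\alpha+\eta}\rceil$. Each half of $I(d)$ has fall $d$. By (A), (B) and (14), this forces $g(I(d))\le Cd\le n^{1/\alpha}$. So Lemma 4(b) applies to all $J\subset I(d)$, and with (A) it gives (i).

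The length of $I(d)$ is at most the sum of $\min(\xi,Cd)$ over the cells of $Q_n$. This sum is $\prec n$ by Bernstein's inequality, which gives the upper bound on the length.

If $Z(d)\ge d$, then $R(I(d))\ge d/2$ by (i). Lemma 3 bounds $R$ on the central block of $2\lceil d^{\alpha-\varepsilon}\rceil$ cells by $\prec d^{1-\varepsilon/\alpha}$. So $I(d)$ is not contained in that block, which gives the lower bound on the length.

Finally, by (i), an interval with rise at least $\varepsilon d/4$ has $R\ge\varepsilon d/5$. Lemma 3 with $\ell=\lfloor d^{\alpha-\eta}\rfloor$ shows that $I(d)$ contains $\prec d^{2\eta}$ disjoint such intervals. This is at most $d^{c_1/4}$ if $\eta$ is small. ∎

### 5.4 Proofs of Theorems 1 and 2

We record three properties of $W$. They all use the same observation: at a point where the drawdown of $W_\pm$ equals $u$, its running maximum is at least $Z_\pm(u)$.

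1. We have $\operatorname{rise}(I(d))\ge Z(d)$, and each half of $I(d)$ has fall $d$.
2. If $Z(u)\ge u$ for all $u\in[d_*,d]$, then $\operatorname{fall}(I(d))\le d+d_*$. Indeed, a fall across the origin between points with drawdowns $u_1\le u_2\le d$ is at most $u_1+u_2-Z(u_1)$.
3. An increment of $W$ over a subinterval of $I(d)$ containing the origin is at most $Z(d)$. An increment over a subinterval of one half is at most $u+Z(d)-Z(u)$, where $u$ is the drawdown at the endpoint closer to the origin.

*Proof of Theorem 1.* Fix a small $\varepsilon>0$, and assume (i) and (ii) of Proposition 3.

**Upper bound.** Put $\psi(u)=u-Z(u)$, and suppose $\psi(d)\ge\varepsilon d$ for some $d\in[D^\varepsilon,D]$. Let $g=d^{1-c_1/2}$. We claim that
$$\operatorname{rise}(I(d'))\le d'-g\qquad\text{for some }d'\in[\varepsilon d/2,d].\tag{17}$$

The function $\psi$ starts at $0$ and has only downward jumps. For $v\in[\varepsilon d/2,\varepsilon d]$, let $d_v\in[v,d]$ be the first point with $\psi(d_v)=v$. If (17) fails, then $I(d_v)$ contains an interval $K_v$ with $W(K_v)>d_v-g>Z(d_v)$.

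By property 3, $K_v$ lies in one half of $I(d_v)$, and the drawdown $u$ at its inner endpoint satisfies $\psi(u)>v-g$. So $u>d_{v'}$ whenever $v'\le v-2g$, and $K_v$ is disjoint from $I(d_{v'})$. Letting $v$ increase in steps of $2g$ gives at least $\varepsilon d^{c_1/2}/4$ disjoint intervals with rise at least $\varepsilon d/4$. This contradicts (ii), and proves (17).

By (17), (i) and property 1, Lemma 1(b) applies to the halves of $I(d')$, with $u=d'-g/2$ and margin $g/4$. So, w.o.p., $\mathcal C$ is contained in
$$[-2D^{\alpha+\varepsilon},2D^{\alpha+\varepsilon}]\times[-2e^D,2e^D].$$
Apply (iii) with $\theta=1-\varepsilon$. Conditionally on $0\in\Lambda$, the cluster leaves this box with probability at most $D^{-\lambda+O(\varepsilon)}$.

To remove the conditioning, let $r=\lceil\log^2D\rceil$. By exponential decay at $p<1/2$, w.o.p., if $\mathcal C$ reaches $\partial B_r$ then it contains a vertex of $(\Lambda\times\mathbb Z)\cap B_r$. A union bound over the vertices of $B_r$ gives the same estimate under $\mathbb P_{p,q}$, for the box enlarged by $r$.

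**Lower bound.** Condition again on $0\in\Lambda$, and suppose $Z(d)\ge(1+4\varepsilon)d$ on $[D^\varepsilon,D]$. By (iii), this has probability at least $D^{-\lambda-O(\varepsilon)}$.

Choose $d_0<\dots<d_k=D$ with $d_{i+1}=(1+\varepsilon)d_i$ and $D^{2\varepsilon}\le d_0\le2D^{2\varepsilon}$. By (i) and properties 1 and 2,
$$R(I(d_i))\ge(1+\tfrac72\varepsilon)d_i,\qquad F(I(d_{i+1}))\le(1+\tfrac32\varepsilon)d_i.$$
Apply Lemma 1(a) with $u_i=(1+\frac52\varepsilon)d_i$ and $g_i=\varepsilon d_i$. With probability at least $1/2$, some cluster meets $I(d_0)\times\{0\}$, reaches height $e^D$, and joins the sides of $I(D)$. By (ii), $I(d_0)$ has length at most $D^{6\varepsilon}$, and $I(D)$ has length at least $D^{\alpha-\varepsilon}$.

The event $0\in\Lambda$ has probability $1/\bar\xi$, and $\mathbb P_{p,q}$ is translation invariant. A union bound over the vertices of $[-D^{6\varepsilon},D^{6\varepsilon}]\times\{0\}$ therefore gives the following. With probability at least $D^{-\lambda-O(\varepsilon)}$, the cluster $\mathcal C$ reaches height $e^D$ and horizontal distance $D^{\alpha-\varepsilon}/3$.

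For the first two assertions of the theorem, take $D=\frac12\log n$ in the upper bound and $D=\log n$ in the lower bound. For the third, take $D=n^{1/(\alpha+2\varepsilon)}$ and $D=n^{1/(\alpha-2\varepsilon)}$, respectively. Letting $\varepsilon\to0$ completes the proof. ∎

*Proof of Theorem 2.* The distance from $0$ to the next point of $\Lambda$ is a fixed finite random variable. By (4) and Proposition 1(a), we may therefore condition on $0\in\Lambda$.

Take $D=n$, and apply (A) and Lemma 4(b) to $Q_{n'}$, with $n'=\lceil n^{1+\eta}\rceil$ and $\eta$ small. With probability tending to one, no cell meeting $[0,n)$ has more than $(n')^{1/\alpha}$ columns. Then $R([0,n))$ and $F([0,n))$ equal the rise and fall of $W$ on $[0,n]$, up to $o(n^{1/\alpha})$.

The strip $[0,n)$ contains $(1+o(1))n/\bar\xi$ cells. For $\phi<2$, the conclusion follows from the stable functional limit theorem for $X$. For $\phi>2$, it follows from (16) and its reverse, with $\sigma>0$ by Lemma 6. ∎

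## References

1. J. Bertoin. *Lévy Processes*. Cambridge University Press, 1996.
2. E. Borel, M. Sá, R. Sanchis and R. W. C. Silva. Near-critical percolation with sparse reinforcements. arXiv:2608.17073, 2026.
3. M. B. Castro, R. Sanchis and R. W. C. Silva. Critical percolation on slabs with random columnar disorder. arXiv preprint, 2024.
4. D. Cheliotis. Diffusion in random environment and the renewal theorem. *Ann. Probab.* 33, 1760–1781, 2005.
5. D. Cheliotis. One-dimensional diffusion in an asymmetric random environment. *Ann. Inst. H. Poincaré Probab. Statist.* 42, 715–726, 2006.
6. H. Duminil-Copin, M. R. Hilário, G. Kozma and V. Sidoravicius. Brochette percolation. *Israel J. Math.* 225, 479–501, 2018.
7. R. Durrett. *Probability: Theory and Examples*, 5th ed. Cambridge University Press, 2019.
8. D. S. Fisher. Critical behavior of random transverse-field Ising spin chains. *Phys. Rev. B* 51, 6411–6461, 1995.
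9. G. Grimmett. *Percolation*, 2nd ed. Springer, 1999.
10. M. R. Hilário, M. Sá, R. Sanchis and A. Teixeira. Phase transition for percolation on a randomly stretched square lattice. *Ann. Appl. Probab.* 33, 3145–3168, 2023.
11. R. Juhász and F. Iglói. Percolation in a random environment. *Phys. Rev. E* 66, 056113, 2002.
12. D. Karevski, Y.-C. Lin, H. Rieger, N. Kawashima and F. Iglói. Random quantum magnets with broad disorder distribution. *Eur. Phys. J. B* 20, 267–276, 2001.
13. A. E. Kyprianou. *Fluctuations of Lévy Processes with Applications*, 2nd ed. Springer, 2014.
14. P. Le Doussal, C. Monthus and D. S. Fisher. Random walkers in one-dimensional random environments: exact renormalization group analysis. *Phys. Rev. E* 59, 4795–4840, 1999.
15. L. Leproult and M. E. Vares. Critical oriented percolation enhanced along random supercritical horizontal lines. arXiv:2610.18312, 2026.
16. R. M. Łochowski. On a generalisation of the Hahn–Jordan decomposition for real càdlàg functions. *Colloq. Math.* 132, 121–138, 2013.
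17. B. M. McCoy and T. T. Wu. Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics. *Phys. Rev.* 176, 631–643, 1968.
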